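\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem*{nota}{\sc Notations}

\theoremstyle{remark}
\newtheorem{rmk}{\sc Remark}

\newcommand{\kk}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\itemt}{\item[$\triangleright$]}

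\title{Exponential lower bounds for matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buchweitz, Greuel and Schreyer conjectured that the size of a matrix factorization of a smooth hypersurface is exponential in the number of variables. We prove this exponential growth for hypersurfaces of any fixed degree, over any field and in particular over the complex numbers. We also prove it for all isolated singularities whose Milnor number is at most exponential. It follows that, in characteristic zero and in fixed degree, the least size of a matrix factorization of a form is exponential in its strength. The base of our exponential depends on the degree, and it is the conjectured one only for quadrics.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An irreducible polynomial may become a product once matrices are allowed as factors. A matrix factorization of size $b$ of a polynomial or power series $W$ is a pair of $b\times b$ matrices $\varphi,\psi$ such that $\varphi\psi=\psi\varphi=W\cdot \mathrm{Id}$. It is called reduced when all its entries vanish at the origin. By a theorem of Eisenbud \cite{Eisenbud80}, reduced factorizations describe the maximal Cohen--Macaulay modules without free summand over the hypersurface $W=0$. When $W$ defines a smooth projective hypersurface, the graded ones describe the vector bundles without intermediate cohomology. For instance, the factorizations of a quadratic form come from Clifford modules and give the spinor bundles.\\

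We are concerned here with how small a reduced factorization can be. Buchweitz, Greuel and Schreyer \cite{BGS87} conjectured that
\[
b\geq 2^{\lfloor (r-1)/2\rfloor}
\]
whenever $W$ is a form in $r$ variables which defines a smooth hypersurface. This is true and sharp for quadrics, see \cite{Knorrer87} and \cite{BEH87}. Erman \cite{Erman21} proved the conjecture for a generic form of given degree and strength. Bundles of rank two and three are treated in \cite{KRR07} and \cite{Tripathi17}, and the case where $\varphi$ has linear entries is studied in \cite{BES17}. However, for an arbitrary smooth complex hypersurface of degree at least three, the lower bounds that we know of in the literature are linear in $r$. They go back to Bruns \cite{Bruns81}. Our first result gives the predicted exponential growth in every degree.

\begin{thm*}
Let $W$ be a form of degree $d\geq 2$ over a field, and let $c$ be the codimension of the zero locus of its partial derivatives. The size $b$ of any reduced matrix factorization of $W$ satisfies
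\[
2b\ \geq\ \beta_d^{\,c}\ ,\qquad\text{where}\quad \beta_d:=\left(\frac{d^{\,d}\,(d-2)^{d-2}}{(d-1)^{2d-2}}\right)^{1/4}\geq\ e^{1/(4d-4)}\ .
\]
\end{thm*}

For a smooth complex hypersurface, $c$ is the number of variables. The factorization need not be graded, and one may add to $W$ arbitrary terms of degree higher than $d$. We have $\beta_2=\sqrt2$, $\beta_3=(27/16)^{1/4}$ and $\beta_4=(1024/729)^{1/4}$. So the theorem settles the order of growth in each degree, but it does not prove the conjectured inequality itself, which asks for the base $\sqrt 2$ in all degrees.\\

Two consequences follow. First, on a smooth hypersurface of degree $d$ and dimension $n$, a vector bundle without intermediate cohomology splits as soon as its rank is less than $\beta_d^{\,n+1}/2d$. A similar statement holds for complete intersections. Second, a sum of $s$ products has a factorization of size $2^{s-1}$, and we obtain a converse: a complex form of degree $d$ with a reduced factorization of size $b$ is a sum of at most $4(d-1)^2\log(2b)$ products of forms of lower degree.\\

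The method is not restricted to homogeneous singularities. In general, the part of the degree is played by the $r$-th root of the Milnor number.

\begin{thm*}
Let $W$ be a power series in $r$ variables over a field, with finite Milnor number $\mu$, and let $\lambda=\mu^{1/r}$. The size $b$ of any reduced matrix factorization of $W$ satisfies
\[
2b\ \geq\ \exp\left(\frac{r}{15\,\lambda\,(3+\log\lambda)^2}\right).
\]
\end{thm*}

Where does the exponential come from? The differential of a matrix factorization has curvature $W$, but the differential of its endomorphism algebra squares to zero. This algebra receives a map from the Koszul complex of the partial derivatives of $W$. We tensor it with a truncated \v{C}ech complex of a line bundle on $(\PP^1)^{r-1}$. The Koszul complex forces the global sections of the line bundle to become boundaries, and they can only be hit by the cohomology of its negative twists. So the endomorphism algebra is large as soon as the line bundle has many sections and its negative twists have little cohomology. Finding such a line bundle amounts to finding a polynomial which is large at $0$ and small at the first positive integers.\\

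The ingredients have the following origins. The line bundles are those which Eisenbud and Schreyer \cite{ES09} used to construct supernatural bundles. Their pairing with free complexes was developed by Eisenbud and Erman \cite{EE17}, and Zoller \cite{Zoller20} applied Boij--S\"oderberg theory to the toral rank. Maps out of Koszul complexes are a classical tool for rank inequalities in transformation groups \cite{AP93}. The extremal problem for polynomials is of the kind studied in \cite{CR92} and \cite{BEK99}. Exponential bounds for related rank conjectures were obtained by Walker \cite{Walker17} with Adams operations and by VandeBogert \cite{VandeBogert26} in characteristic two. Our proof needs neither a nonzero Euler characteristic nor a Frobenius map.

\subsection*{Layout}

The first section introduces pointed modules and attaches one to each matrix factorization. The second one builds the test complexes and collects two facts about polynomials. The third section contains the main argument, a lower bound for the rank of a pointed module. The fourth one deduces the two theorems above and their consequences. An appendix explains why this argument cannot reach the base $\sqrt2$.

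\subsection*{Preliminaries}

\begin{itemize}
\itemt The ground field $\kk$ is arbitrary. For an integer $r\geq1$, we write $S=\kk[x_1,\ldots,x_r]$ with its standard grading and $Q=\kk[[x_1,\ldots,x_r]]$. The maximal ideal of $Q$ is $\mm$. Dimensions are taken over $\kk$.
\itemt The initial form of a nonzero element of $Q$ is its nonzero homogeneous component of lowest degree. This degree is the order of the element.
\itemt The Milnor number of $W\in Q$ is the dimension of $Q/(\partial_1W,\ldots,\partial_rW)$.
\itemt Logarithms are natural and $0^0=1$.
\itemt For a real number $\lambda\geq1$, we set
\[
\gamma(\lambda):=\left(1+\frac1\lambda\right)^{\lambda+1}\left(1-\frac1\lambda\right)^{\lambda-1}=\exp\left(2\int_0^1\artanh\frac{y}{\lambda}\,dy\right).
\]
The second expression shows that $\gamma$ is decreasing and that $\gamma(\lambda)\geq e^{1/\lambda}$. Moreover, $\beta_d=\gamma(d-1)^{1/4}$.
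\end{itemize}

\section{Matrix factorizations and pointed modules}

This section isolates the structure on the endomorphisms of a matrix factorization that the rest of the paper uses.

\subsection{Differential modules}

\begin{defin}[Differential modules]
A \textit{differential module} is a $\ZZ/2$-graded $Q$-module $A$ with an odd $Q$-linear map $\delta:A\to A$ such that $\delta^2=0$. Morphisms are even $Q$-linear maps which commute with the differentials. We write $H(A)=\ker\delta/\operatorname{im}\delta$. We say that $A$ is \textit{minimal} if it is free of finite rank and if $\delta(A)\subset\mm A$. Its rank is the sum of the ranks of its even and odd parts.
\end{defin}

A complex is regarded as a differential module by reducing its grading modulo $2$, so that $H$ stands for its total homology. Tensor products follow the Koszul sign rule. If $A$ has a finite filtration by differential submodules, then $\dim H(A)$ is at most the sum of the dimensions of the homologies of the successive quotients.

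\begin{defin}[Koszul complexes]
Let $f=(f_1,\ldots,f_c)$ be a sequence of elements of $Q$ or of $S$. The \textit{Koszul complex} $K(f)$ is the free module with a basis element $e_I$ in homological degree $|I|$ for each subset $I=\{i_1<\cdots<i_j\}$ of $\{1,\ldots,c\}$, and with the differential
\[
e_I\mapsto\sum_{a=1}^j(-1)^{a-1}f_{i_a}\,e_{I\setminus\{i_a\}}\ .
\]
We write $1$ for $e_\emptyset$, and $K(x)$ for the Koszul complex of $(x_1,\ldots,x_r)$.
\end{defin}

\subsection{Pointed modules}

\begin{defin}[Pointed modules]
Let $f$ be a finite sequence of elements of $\mm$. A \textit{pointed module of type} $f$ is a minimal differential module $A$ together with a morphism $\iota:K(f)\to A$ such that $\iota(1)\notin\mm A$.
\end{defin}

\begin{lemma}\label{lemma:operations}
Let $A$ be a pointed module of type $f$ and of rank $h$.
\begin{enumerate}
\item Let $Q\to Q'$ be a local homomorphism to a power series ring over an extension of $\kk$. Then $A\otimes_QQ'$ is a pointed module of rank $h$ over $Q'$, whose type is the image of $f$.
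\item For any $j\geq1$, there is a pointed module of rank $h^j$ over the power series ring in $jr$ variables, whose type consists of $j$ copies of $f$ written in disjoint sets of variables.
\end{enumerate}
\end{lemma}

\begin{proof}
A local homomorphism preserves minimality. The condition $\iota(1)\notin\mm A$ means that $\iota(1)$ belongs to a basis of $A$, so it is preserved too. This proves the first point. For the second one, extend the scalars along the $j$ inclusions of $Q$ into the ring in $jr$ variables and take the tensor product of the resulting modules. It is minimal, it receives a morphism from the tensor product of the Koszul complexes, and $\iota(1)\otimes\cdots\otimes\iota(1)$ belongs to a basis.
\end{proof}

We call the module of the second point the $j$-th \textit{external power} of $A$.

\subsection{The endomorphism algebra of a matrix factorization}

\begin{defin}[Matrix factorizations]
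Let $W$ be a nonzero element of $Q$. A \textit{reduced matrix factorization} of $W$ of size $b\geq1$ is a pair $(\varphi,\psi)$ of $b\times b$ matrices with entries in $\mm$ such that $\varphi\psi=\psi\varphi=W\cdot\mathrm{Id}$.
\end{defin}

Its existence implies that $W\in\mm^2$. The homotopies in the next proof are well known, see for instance \cite{Dyckerhoff11}.

\begin{prop}\label{prop:end}
Suppose that $W$ has a reduced matrix factorization of size $b$. For any finite sequence $f$ of elements of the ideal $(\partial_1W,\ldots,\partial_rW)$, there exists a pointed module of type $f$ and of rank $(2b)^2$.
\end{prop}

\begin{proof}
Let $P=Q^b\oplus Q^b$, where the first summand is even and the second one is odd. Let $D$ be the odd endomorphism of $P$ with components $\varphi$ and $\psi$, so that $D^2=W\cdot\mathrm{Id}$. The algebra $A=\End_Q(P)$ is free of rank $(2b)^2$ and carries the odd derivation
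\[
\delta(a)=Da-(-1)^{|a|}aD\ .
\]
We have $\delta^2(a)=Wa-aW=0$. Moreover, $\delta(A)\subset\mm A$ because the factorization is reduced.

Differentiating the entries of the equation $D^2=W\cdot\mathrm{Id}$ gives $\delta(\partial_iD)=\partial_iW\cdot\mathrm{Id}$. Hence there are odd elements $\eta_i\in A$ such that $\delta(\eta_i)=f_i\cdot\mathrm{Id}$. Set $\iota(1)=\mathrm{Id}$ and
\[
\iota(e_I)=\eta_{i_1}\cdots\eta_{i_j}\quad\text{for }I=\{i_1<\cdots<i_j\}\ .
\]
By the Leibniz rule, $\iota$ commutes with the differentials. Finally, $\mathrm{Id}\notin\mm A$.
\end{proof}

\section{Test complexes and polynomials}

In this section, we attach a complex of graded modules to each polynomial with positive integer roots. We then show that such polynomials solve a weighted extremal problem, and we recall the polynomials which will give our estimates. Throughout the section, $n=r-1$.

\subsection{Test complexes}

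Let $Y=(\PP^1)^n$, with homogeneous coordinates $[a_i:b_i]$ on the $i$-th factor, and let $\LL=\OO(1,\ldots,1)$. The $r$ coefficients of the polynomial $\prod_{i=1}^n(a_iT+b_i)$ are sections of $\LL$. They have no common zero, since a product of nonzero polynomials is nonzero. We identify them with $x_1,\ldots,x_r$. As $\LL$ is ample, the open sets $U_i=\{x_i\neq0\}$ form an affine cover of $Y$. For a nonempty set $I$ of indices, we write $U_I=\bigcap_{i\in I}U_i$.

\begin{defin}[Test complexes]\label{defin:test}
Let $w_1,\ldots,w_n$ be positive integers and let
\[
p(w)=\prod_{i=1}^n(w_i-w)\ ,\qquad\EE=\OO(w_1-1,\ldots,w_n-1)\ .
\]
The \textit{test complex} $C$ of $p$ is the direct sum over $m\in\ZZ$ of the alternating \v{C}ech complexes $C_m$ of the sheaves $\EE\otimes\LL^m$. Thus
\[
C^j=\bigoplus_{|I|=j+1}\ \bigoplus_{m\in\ZZ}\Gamma(U_I,\EE\otimes\LL^m)\ ,\qquad 0\leq j\leq n\ .
\]
It is a bounded complex of graded $S$-modules. We call $m$ the \textit{internal degree}.
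\end{defin}

These line bundles are the ones of \cite[\S6]{ES09}.

\begin{nota}
We write $C_{\geq a}$ for the subcomplex of internal degrees at least $a$. For $a\leq b$, we set $C_{[a,b]}=C_{\geq a}/C_{\geq b+1}$. This quotient is annihilated by a power of $(x_1,\ldots,x_r)$, so it is a complex of $Q$-modules. We denote by $V=\Gamma(Y,\EE)$ the space of global sections of $\EE$. It is the space of cycles in $C^0_0$ and its dimension is $p(0)$.
\end{nota}

\begin{prop}\label{prop:test}
Let $C$ be the test complex of $p$.
\begin{enumerate}
\item For any integer $m$, we have $\dim H(C_m)=|p(-m)|$.
\item Let $g=(g_1,\ldots,g_r)$ be a regular sequence of forms of positive degrees in $S$. Then $C\otimes_SK(g)$ is acyclic.
\item Let $A$ be a minimal differential module of rank $h$. Then
\[
\dim H(C_{[a,b]}\otimes_QA)\leq h\sum_{m=a}^b|p(-m)|\ .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The total cohomology of $\OO(k)$ on $\PP^1$ has dimension $|k+1|$. So the first point follows from the K\"unneth formula.

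The summand of $C^j$ indexed by $I$ is a module over $S[x_i^{-1}]$ for any $i\in I$. The ideal $(g)$ contains a power of $x_i$, so $K(g)$ becomes contractible over this ring. Hence each $C^j\otimes_SK(g)$ is acyclic. The second point follows because $C$ is bounded.

For the third point, filter $C_{[a,b]}\otimes_QA$ by the submodules $C_{[m,b]}\otimes_QA$. Since $A$ is minimal, the successive quotients are the complexes $C_m\otimes_\kk A/\mm A$, with the zero differential on the second factor. We conclude by the first point.
\end{proof}

\subsection{Polynomials with integer roots}

The following standard fact from linear programming will allow us to forget the condition on the roots of $p$.

\begin{lemma}\label{lemma:roots}
Let $M>n$ be an integer and let $c_1,\ldots,c_M$ be positive real numbers. On the set of real polynomials $p$ of degree at most $n$ such that $p(0)=1$, the function
\[
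\|p\|=\sum_{w=1}^Mc_w|p(w)|
\]
attains its minimum at a polynomial which has $n$ distinct roots in $\{1,\ldots,M\}$.
\end{lemma}

\begin{proof}
As $M>n$, this function is a norm on the polynomials of degree at most $n$. So the minimum exists. Among the minimizers, let $p$ be one with the largest number of roots in $\{1,\ldots,M\}$, and suppose that this number is less than $n$. Then there is a nonzero polynomial $q$ of degree at most $n$ which vanishes at $0$ and at these roots. The set
\[
Z=\{-p(w)/q(w)\ :\ 1\leq w\leq M,\ q(w)\neq0\}
\]
is finite, nonempty, and does not contain $0$. Let $\tau_0$ be an element of $Z$ of least absolute value. On the interval $|\tau|\leq|\tau_0|$, the function $\tau\mapsto\|p+\tau q\|$ is affine and has a minimum at $0$. So it is constant there. Thus $p+\tau_0q$ is a minimizer with more roots in $\{1,\ldots,M\}$ than $p$, which is a contradiction.
\end{proof}

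\subsection{Discrete Chebyshev polynomials}

\begin{nota}
For integers $0\leq m<M$, we set
\[
\Pi(m,M):=\prod_{i=1}^m\left(\frac{M+i}{M-i}\right)^{1/2}=\exp\left(\sum_{i=1}^m\artanh\frac iM\right).
\]
\end{nota}

Since $\artanh$ is increasing and $\artanh y\geq y$ on $[0,1)$, we have
\begin{equation}\label{eq:pi}
\frac{m^2}{2M}\ \leq\ \int_0^m\artanh\frac yM\,dy\ \leq\ \log\Pi(m,M)\ \leq\ \int_0^{m+1}\artanh\frac yM\,dy\ .
\end{equation}

\begin{lemma}\label{lemma:gram}
Let $M\geq1$. There are real polynomials $q_0,\ldots,q_{M-1}$, orthogonal for the counting measure on $\{1,\ldots,M\}$, such that $q_m$ has degree $m$, $q_m(0)=1$ and
\[
\sum_{w=1}^Mq_m(w)^2=\frac{M}{(2m+1)\,\Pi(m,M)^2}\ .
\]
In particular, $\sum_{w=1}^M|q_m(w)|\leq M/\Pi(m,M)$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the forward difference operator. By \cite[\S2.8]{Szego75}, the polynomials
\[
t_m(y)=m!\,\Delta^m\left[\binom ym\binom{y-M}m\right],\qquad0\leq m<M\ ,
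\]
have degree $m$, are orthogonal on $\{0,\ldots,M-1\}$, and satisfy
\[
\sum_{y=0}^{M-1}t_m(y)^2=\frac{M(M^2-1^2)\cdots(M^2-m^2)}{2m+1}\ .
\]
As $\binom ym$ vanishes at $y=0,\ldots,m-1$, only one term of the $m$-th difference contributes at $y=-1$. We get
\[
t_m(-1)=(-1)^m\,m!\binom{-1}m\binom{-1-M}m=(-1)^m(M+1)\cdots(M+m)\ .
\]
So we can take $q_m(w)=t_m(w-1)/t_m(-1)$. The last assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{The rank of a pointed module}

We now pair pointed modules with test complexes. This gives an inequality for each polynomial of degree less than $r$, from which the exponential bounds follow.

\subsection{Statement of the result}

\begin{thm}\label{thm:main}
Let $A$ be a pointed module of type $f=(f_1,\ldots,f_r)$ and of rank $h$ over $Q=\kk[[x_1,\ldots,x_r]]$.
\begin{enumerate}
\item Suppose that the $f_i$ are nonzero and that their initial forms are a regular sequence in $S$. Let $\lambda$ be the mean of their orders. Then
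\[
h\geq\gamma(\lambda)^{r/2}\ .
\]
\item Suppose that $Q/(f)$ has finite dimension $\ell$, and let $\lambda=\ell^{1/r}$. Then
\[
h\geq\exp\left(\frac r{e^2\,\lambda\,\big(2+\log(2\lambda)\big)^2}\right).
\]
\end{enumerate}
\end{thm}

\subsection{Key lemma}

\begin{lemma}[Key Lemma]\label{lemma:key}
Let $A$ be a pointed module of type $f=(f_1,\ldots,f_r)$ and of rank $h$. Let $p$ be a real polynomial of degree less than $r$.
\begin{enumerate}
\item Under the first hypothesis of Theorem \ref{thm:main}, let $M$ be the sum of the orders of the $f_i$. Then
\[
|p(0)|\leq h\sum_{w=1}^M|p(w)|\ .
\]
\item Under the second hypothesis, for any integer $M\geq r$,
\[
|p(0)|\leq h\sum_{w=1}^M|p(w)|+2^r\ell\sum_{w=M-r+1}^M|p(w)|\ .
\]
\end{enumerate}
\end{lemma}

The proof rests on three lemmas. In their statements, $p$ is a polynomial as in Definition \ref{defin:test}, $C$ is its test complex, $M\geq r$ is an integer and $N=C_{[-M,0]}$. We consider the linear map
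\begin{align*}
\sigma:V&\to H\big(N\otimes_QK(f)\big)\\
s&\mapsto[s\otimes1]\ .
\end{align*}
The first lemma bounds the kernel of $\sigma$, and the other two bound its image.

\begin{lemma}\label{lemma:kernel}
If there is a pointed module $A$ of type $f$ and of rank $h$, then
\[
\dim\ker\sigma\leq h\sum_{w=1}^M|p(w)|\ .
\]
\end{lemma}

\begin{proof}
Since $A$ is free, we have an exact sequence of differential modules
\[
0\to C_{[0,0]}\otimes_QA\to N\otimes_QA\to C_{[-M,-1]}\otimes_QA\to0\ .
\]
Since $A$ is minimal, the homology of the first term is $H(C_0)\otimes_\kk A/\mm A$. The class of $\iota(1)$ in $A/\mm A$ is nonzero. So the map $s\mapsto[s\otimes\iota(1)]$ embeds $V$ into this homology.

If $\sigma(s)=0$, then applying $\mathrm{Id}\otimes\iota$ shows that $s\otimes\iota(1)$ is a boundary in $N\otimes_QA$. Hence $\ker\sigma$ embeds into the kernel of
\[
H(C_{[0,0]}\otimes_QA)\to H(N\otimes_QA)\ .
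\]
This kernel is a quotient of $H(C_{[-M,-1]}\otimes_QA)$, whose dimension is bounded by Proposition \ref{prop:test}.
\end{proof}

\begin{lemma}\label{lemma:image1}
Suppose that the initial forms $g_1,\ldots,g_r$ of $f_1,\ldots,f_r$ are a regular sequence, of degrees $d_1,\ldots,d_r$, and that $M=d_1+\cdots+d_r$. Then $\sigma=0$.
\end{lemma}

\begin{proof}
For $I\subset\{1,\ldots,r\}$, let $d_I=\sum_{i\in I}d_i$. Consider
\[
\Phi=\bigoplus_IC_{[-d_I,\,M-d_I]}\otimes e_I\ .
\]
As $f_i\in\mm^{d_i}$, multiplication by $f_i$ is a well defined map from $C_{[a,b]}$ to $C_{[a+d_i,b+d_i]}$. These maps commute with each other and with the \v{C}ech differential. So the formula for the differential of a tensor product with $K(f)$ makes $\Phi$ a complex.

Give the weight $m+d_I$ to the summand $C_m\otimes e_I$. The weights in $\Phi$ range from $0$ to $M$, and the differential does not lower them. For the resulting finite filtration, the quotient of weight $t$ is the component of internal degree $t$ of $C\otimes_SK(g)$, where $e_I$ has degree $d_I$. It is acyclic by Proposition \ref{prop:test}. Thus $\Phi$ is acyclic.

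Since $0\leq d_I\leq M$, we have $C_{\geq-d_I}\subset C_{\geq-M}$ and $C_{\geq M-d_I+1}\subset C_{\geq1}$. These inclusions induce a morphism $\Phi\to N\otimes_QK(f)$. For $s\in V$, the element $s\otimes1$ is a cycle of $\Phi$. So it is a boundary in $\Phi$, and therefore also in $N\otimes_QK(f)$.
\end{proof}

\begin{lemma}\label{lemma:image2}
Suppose that $Q/(f_1,\ldots,f_r)$ has finite dimension $\ell$. Then
\[
\dim\operatorname{im}\sigma\leq2^r\ell\sum_{w=M-r+1}^M|p(w)|\ .
\]
\end{lemma}

\begin{proof}
Let $G=C_{\geq-M}\otimes_SQ$. It is a bounded complex of $Q$-modules which maps to $N$, and the elements of $V$ are cycles of $G$. So $\sigma$ factors through $H(G\otimes_QK(f))$. The sequence $f$ is a system of parameters of $Q$, so $K(f)$ is a free resolution of $Q/(f)$. A composition series of $Q/(f)$ then gives
\[
\dim H\big(G\otimes_QK(f)\big)=\dim\Tor^Q\big(G,Q/(f)\big)\leq\ell\cdot\dim\Tor^Q(G,\kk)\ .
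\]
The ring $Q$ is flat over $S$, and the $x_i$ annihilate the homology of $C_{\geq-M}\otimes_SK(x)$. Hence
\[
\Tor^Q(G,\kk)\cong H\big(C_{\geq-M}\otimes_SK(x)\big)\ .
\]

Give $e_I$ the internal degree $|I|$. The complex $C_{\geq-M}\otimes_SK(x)$ is the direct sum of its components of internal degree $t$. For $t\geq-M+r$, this component coincides with that of $C\otimes_SK(x)$, so it is acyclic by Proposition \ref{prop:test}. The sum of the other components has a finite filtration whose quotients are the complexes $C_m\otimes e_I$ with $m\geq-M$ and $m+|I|<-M+r$. Here $-M\leq m\leq-M+r-1$, and there are at most $2^r$ sets $I$ for each $m$. The first point of Proposition \ref{prop:test} gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:key}]
In both cases, $M\geq r$ and the required inequality has the form $|p(0)|\leq\sum_{w=1}^Mc_w|p(w)|$, with positive weights $c_w$ which do not depend on $p$. It is obvious if $p(0)=0$, and it is invariant under rescaling of $p$. So, by Lemma \ref{lemma:roots}, it is enough to prove it when $p(w)=\prod_{i=1}^{r-1}(w_i-w)$ with positive integers $w_i$. In this case,
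\[
p(0)=\dim V=\dim\ker\sigma+\dim\operatorname{im}\sigma\ .
\]
The first inequality follows from Lemmas \ref{lemma:kernel} and \ref{lemma:image1}. The second one follows from Lemmas \ref{lemma:kernel} and \ref{lemma:image2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

In each case, a suitable polynomial gives the bound up to a factor which is subexponential in $r$. External powers then remove this factor.

\begin{proof}[Proof of Theorem \ref{thm:main}]\leavevmode
\begin{itemize}
\itemt Assume the first hypothesis and let $M=\lambda r$. The Key Lemma, applied to the polynomial $q_{r-1}$ of Lemma \ref{lemma:gram}, gives
\[
h\geq\Pi(r-1,M)/M\ .
\]
The $j$-th external power of $A$ satisfies the same hypothesis, with $h$, $r$ and $M$ replaced by $h^j$, $jr$ and $jM$. By \eqref{eq:pi}, we obtain
\[
j\log h\geq\int_0^{jr-1}\artanh\frac y{jM}\,dy-\log(jM)\ .
\]
Dividing by $j$ and letting $j$ tend to infinity, we find
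\[
\log h\geq\int_0^r\artanh\frac yM\,dy=\frac r2\log\gamma(\lambda)\ .
\]

\itemt Assume the second hypothesis. Since the $f_i$ lie in $\mm$, we have $\lambda\geq1$. Set
\[
\theta=\frac2{2+\log(2\lambda)}\in(0,1)\ ,\qquad\rho=(2\lambda)^{1/(1-\theta)}=2e^2\lambda\ ,
\]
and
\[
M=\lceil\rho r\rceil\ ,\qquad a=\lceil(1-\theta)r\rceil\ ,\qquad m=r-1-a\ .
\]
Suppose first that $m\geq0$, and consider the polynomial $p(w)=q_m(w)(1-w/M)^a$, of degree $r-1$. We have $p(0)=1$ and $|p(w)|\leq|q_m(w)|$ for $1\leq w\leq M$. Moreover, for $M-r<w\leq M$,
\[
(1-w/M)^a\leq\rho^{-(1-\theta)r}=(2\lambda)^{-r}=\frac1{2^r\ell}\ .
\]
So the Key Lemma, Lemma \ref{lemma:gram} and \eqref{eq:pi} give
\begin{equation}\label{eq:second}
1\leq(h+1)\sum_{w=1}^M|q_m(w)|\leq2hM\exp\left(-\frac{m^2}{2M}\right).
\end{equation}
Now replace $A$ by its $j$-th external power. Then $h$, $r$ and $\ell$ become $h^j$, $jr$ and $\ell^j$, while $\lambda$, $\theta$ and $\rho$ do not change. The corresponding integers $m_j$ and $M_j$ satisfy $m_j/j\to\theta r$ and $M_j/j\to\rho r$. In particular, $m_j\geq0$ for large $j$, so that \eqref{eq:second} applies. Taking logarithms, dividing by $j$ and passing to the limit, we find
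\[
\log h\geq\frac{\theta^2r}{2\rho}=\frac r{e^2\,\lambda\,\big(2+\log(2\lambda)\big)^2}\ .\qedhere
\]
\end{itemize}
\end{proof}

\section{Application to hypersurfaces and complete intersections}

This section derives the two theorems of the introduction from Theorem \ref{thm:main}. It then translates the first one in terms of modules, vector bundles and strength.

\subsection{The size of a matrix factorization}

\begin{thm}\label{thm:degree}
Let $W\in Q$ be a power series of order $d\geq2$, with initial form $W_d$. Let $c$ be the height of the ideal $(\partial_1W_d,\ldots,\partial_rW_d)$ of $S$. The size $b$ of any reduced matrix factorization of $W$ satisfies
\[
2b\geq\beta_d^{\,c}\geq\exp\left(\frac c{4(d-1)}\right).
\]
\end{thm}

\begin{proof}
We may suppose that $\kk$ is algebraically closed and that $c\geq1$. The forms $\partial_iW_d$ define a cone of codimension $c$ in $\kk^r$. Choose a linear subspace $L$ of dimension $c$ which meets this cone only at the origin. The restrictions of these forms to $L$ have degree $d-1$ and no common zero other than the origin. So $c$ general linear combinations of them are a regular sequence $g_1,\ldots,g_c$ in the coordinate ring of $L$.

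Let $f_1,\ldots,f_c$ be the same linear combinations of the series $\partial_iW$. The restriction of $f_i$ to $L$ has initial form $g_i$. By Proposition \ref{prop:end}, there is a pointed module of type $f$ and of rank $(2b)^2$. By Lemma \ref{lemma:operations}, we can restrict it to $L$. The first point of Theorem \ref{thm:main}, in $c$ variables and with $\lambda=d-1$, then gives $(2b)^2\geq\gamma(d-1)^{c/2}=\beta_d^{\,2c}$.
\end{proof}

\begin{rmk}
Suppose that $W_d$ defines a smooth projective hypersurface. Then $c\geq r-1$, and Euler's formula shows that $c=r$ when $d$ is invertible in $\kk$. For a nondegenerate quadratic form in an even number of variables, the theorem reads $b\geq2^{r/2-1}$. This is the bound conjectured in \cite{BGS87}.
\end{rmk}

\begin{thm}\label{thm:milnor}
Let $W\in\mm^2$ have finite Milnor number $\mu$, and let $\lambda=\mu^{1/r}$. The size $b$ of any reduced matrix factorization of $W$ satisfies
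\[
2b\geq\exp\left(\frac r{15\,\lambda\,(3+\log\lambda)^2}\right).
\]
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:end} and the second point of Theorem \ref{thm:main} to $f=(\partial_1W,\ldots,\partial_rW)$. Then take square roots, and use $2e^2<15$ and $\log2<1$.
\end{proof}

\subsection{Cohen--Macaulay modules and vector bundles}

We use the following classical results on a nonzero series $W\in\mm^2$.

\begin{thm}[{\cite[\S6 and \S7]{Eisenbud80}, \cite{Shamash69}}]\label{thm:eisenbud}
Let $N$ be a finitely generated module over $Q/(W)$.
\begin{enumerate}
\item If $N$ is maximal Cohen--Macaulay and not free, then it has a direct summand $\operatorname{coker}\varphi$, where $(\varphi,\psi)$ is a reduced matrix factorization of $W$.
\item If $N$ has infinite projective dimension, then its minimal free resolution is eventually given by a reduced matrix factorization of $W$.
\item The $j$-th Betti number of $N$ over $Q/(W)$ is at most $\sum_{i\geq0}\dim\Tor^Q_{j-2i}(N,\kk)$.
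\end{enumerate}
\end{thm}

\begin{cor}
Suppose that $Q/(W)$ is a domain and that $W$ has order $d\geq2$. Let $N$ be a maximal Cohen--Macaulay module over $Q/(W)$ which is not free. Then the inequalities of Theorems \ref{thm:degree} and \ref{thm:milnor} hold, under their respective hypotheses, with $d\cdot\rk N$ in place of $b$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:eisenbud}, $W$ has a reduced factorization whose size is at most the minimal number of generators of $N$. For a maximal Cohen--Macaulay module, this number is at most the multiplicity, which is $d\cdot\rk N$.
\end{proof}

\begin{defin}[Arithmetically Cohen--Macaulay bundles]
Let $X$ be a smooth projective variety of dimension $n\geq1$, embedded in a projective space. A vector bundle $E$ on $X$ is \textit{arithmetically Cohen--Macaulay} if $H^i(X,E(m))=0$ for $0<i<n$ and for all $m\in\ZZ$. It is \textit{split} if it is a direct sum of line bundles $\OO_X(m)$.
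\end{defin}

\begin{thm}\label{thm:acm}
Suppose that $\kk$ is algebraically closed. Let $X\subset\PP^{n+k}$ be a smooth complete intersection of dimension $n\geq1$, defined by $k\geq1$ forms whose degrees lie between $2$ and $d$. Any arithmetically Cohen--Macaulay bundle $E$ on $X$ which is not split satisfies
\[
\rk E\geq\frac{\beta_d^{\,n+1}}{2^k\deg X}\ .
\]
\end{thm}

The reduction to a hypersurface relies on support varieties.

\begin{thm}[\cite{Avramov89}, \cite{AB00}]\label{thm:support}
Suppose that $\kk$ is algebraically closed. Let $F_1,\ldots,F_k\in\mm^2$ be a regular sequence, and let $N$ be a finitely generated module of infinite projective dimension over $Q/(F_1,\ldots,F_k)$. Then the origin and the nonzero points $a\in\kk^k$ such that $N$ has infinite projective dimension over $Q/(\sum a_iF_i)$ form a Zariski closed cone of positive dimension.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:acm}]
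Let $r=n+k+1$ and let $F_1,\ldots,F_k\in S$ be the equations of $X$. The graded module $N=\bigoplus_mH^0(X,E(m))$ is maximal Cohen--Macaulay over $S/(F_1,\ldots,F_k)$, and it is not free. So its completion $\widehat N$ has infinite projective dimension over $Q/(F_1,\ldots,F_k)$. Let $Z$ be the cone attached to $\widehat N$ by Theorem \ref{thm:support}.

Since $N$ is graded, the substitution $x\mapsto\tau x$, for $\tau\in\kk^\times$, carries $\widehat N$ to an isomorphic module. Hence $Z$ is stable under the maps $(a_i)\mapsto(\tau^{\deg F_i}a_i)$. As $Z$ is a closed cone, it contains the homogeneous component of lowest degree of each of its nonzero points. So there is a nonzero $a\in Z$ such that $W=\sum a_iF_i$ is a form, of some degree $d'$ with $2\leq d'\leq d$.

Apply the last two points of Theorem \ref{thm:eisenbud} to two consecutive Betti numbers of large index. They show that $W$ has a reduced factorization of size $b$, with
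\[
2b\leq\sum_i\dim\Tor_i^S(N,\kk)\ .
\]
After a linear change of coordinates, $x_1,\ldots,x_{n+1}$ is a regular sequence on $N$. The quotient $\overline N$ of $N$ by this sequence has dimension $\deg X\cdot\rk E$. Moreover, $\Tor^S(N,\kk)$ is the Koszul homology of $\overline N$ with respect to the $k$ remaining variables. Therefore
\[
2b\leq2^k\deg X\cdot\rk E\ .
\]

Finally, $X$ is smooth, so the differentials of the $F_i$ are linearly independent at each nonzero point of the cone over $X$. Hence the zero locus of the partial derivatives of $W$ meets this cone only at the origin. It follows that this locus has dimension at most $k$, that is, codimension at least $n+1$. Theorem \ref{thm:degree} gives $2b\geq\beta_{d'}^{\,n+1}\geq\beta_d^{\,n+1}$.
\end{proof}

\subsection{Matrix factorizations and strength}

\begin{defin}[Strength]
The \textit{strength}, or Schmidt rank, of a nonzero form $W$ of degree at least $2$ is the least integer $s$ such that $W=u_1v_1+\cdots+u_sv_s$ for some forms $u_i$, $v_i$ of positive degrees.
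\end{defin}

\begin{thm}[\cite{KLP21}]\label{thm:klp}
Suppose that $\kk$ is algebraically closed of characteristic zero. Let $W$ be a nonzero form of degree $d\geq2$ and of strength $s$, and let $c$ be the codimension of the zero locus of its partial derivatives. Then $s\leq(d-1)c$.
\end{thm}

\begin{cor}
In the situation of Theorem \ref{thm:klp}, the least size $b$ of a reduced matrix factorization of $W$ satisfies
\[
\frac s{4(d-1)^2}\ \leq\ \log(2b)\ \leq\ s\log2\ .
\]
\end{cor}

\begin{proof}
The lower bound combines Theorems \ref{thm:degree} and \ref{thm:klp}. The upper bound is given by a construction from \cite{BGS87}. On $K(u_1,\ldots,u_s)$, seen as an exterior algebra, add to the Koszul differential the left multiplication by $\sum v_ie_{\{i\}}$. The resulting odd operator has entries in $\mm$ and its square is $W\cdot\mathrm{Id}$. So it is a reduced factorization of size $2^{s-1}$.
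\end{proof}

\section*{Appendix A: Limits of the method}

To obtain the base $\sqrt2$ from Proposition \ref{prop:end}, one would need the bound $h\geq2^r$ in Theorem \ref{thm:main}. This appendix gives two reasons why the present argument does not provide it. First, no other choice of polynomial in the first part of the Key Lemma improves the base.

\begin{prop}
Let $M\geq r$ be an integer and let $\lambda=M/r$. Any real polynomial $p$ of degree less than $r$ satisfies
\[
|p(0)|\leq\sqrt r\,\gamma(\lambda)^{r/2}\sum_{w=1}^M|p(w)|\ .
\]
\end{prop}

\begin{proof}
Expand $p$ in the orthogonal family $q_0,\ldots,q_{r-1}$ of Lemma \ref{lemma:gram}. The Cauchy--Schwarz inequality gives
\[
p(0)^2\leq\left(\sum_{m=0}^{r-1}\frac{(2m+1)\,\Pi(m,M)^2}M\right)\sum_{w=1}^Mp(w)^2\leq r\,\Pi(r-1,M)^2\left(\sum_{w=1}^M|p(w)|\right)^2.
\]
By \eqref{eq:pi}, we have $\Pi(r-1,M)\leq\gamma(\lambda)^{r/2}$.
\end{proof}

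Second, the bound $2^r$ is false for pointed modules in general, even when $f$ consists of quadrics. The example is a complex of Iyengar and Walker \cite{IW18}. We only check that it is pointed.

\begin{prop}
Suppose that $\kk$ has characteristic zero and that $r=8$. There is a pointed module of type $(x_1^2,\ldots,x_8^2)$ and of rank $252<2^8$.
\end{prop}

\begin{proof}
Let $\omega$ be the contraction of $K(x)$ by a symplectic form on $\kk^8$. It is a chain map which lowers the homological degree by $2$. Let $F$ be its mapping fibre, with its projection $F\to K(x)$. The complex $F$ is homotopy equivalent to a minimal complex $A$, whose rank is $\dim H(F\otimes_Q\kk)$. By the hard Lefschetz theorem for the exterior algebra of a symplectic space, the kernel and the cokernel of $\omega\otimes\kk$ both have dimension $\binom84+\binom83=126$. So $A$ has rank $252$.

Let $f=(x_1^2,\ldots,x_8^2)$, and let $v:K(f)\to K(x)$ be the chain map which sends $e_I$ to $(\prod_{i\in I}x_i)e_I$. The composite of $\omega v$ with the quasi-isomorphism $K(x)\to\kk$ is zero. So $\omega v$ is null-homotopic, and $v$ lifts to $F$. This gives a morphism $\iota:K(f)\to A$. The class of $\iota(1)$ in $A/\mm A=H(F\otimes_Q\kk)$ maps to the nonzero class of $1$ in $K(x)\otimes_Q\kk$. Hence $\iota(1)\notin\mm A$.
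\end{proof}

So a proof of the conjectured inequality through the algebra $\End_Q(P)$ has to use more of its structure than the morphism from the Koszul complex.

\end{document}
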